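\documentclass[a4paper]{amsart}
\usepackage{amssymb, enumerate}
\usepackage[headings]{fullpage}

\newcommand{\QQ}{\mathbf{Q}}\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}\newcommand{\RR}{\mathbf{R}}
\newcommand{\Af}{\mathbf{A}_f}\newcommand{\BB}{\mathbb{B}}
\newcommand{\Qp}{\QQ_p}\newcommand{\Zp}{\ZZ_p}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\hO}{\widehat{\mathcal{O}}}\newcommand{\tA}{\widetilde{A}}
\newcommand{\bN}{\mathbf{N}}\newcommand{\DdR}{\mathbf{D}_{\mathrm{dR}}}
\newcommand{\sx}{\mathsf{x}}\newcommand{\sy}{\mathsf{y}}
\newcommand{\sz}{\mathsf{z}}\newcommand{\sw}{\mathsf{w}}
\newcommand{\lcyc}{\log\chi_{\mathrm{cyc}}}\newcommand{\Hf}{H^1_{\mathrm{f}}}
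\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\renewcommand{\ge}{\geqslant}\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Bol}{Bol}\DeclareMathOperator{\RC}{RC}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\norm}{norm}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\HT}{HT}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ltheorem}{Theorem}
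\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title{Euler systems for Hilbert modular surfaces in the critical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct non-zero Euler systems for critical twists of the Asai representation of a Hilbert modular form of non-parallel weight, and deduce that the Bloch--Kato Selmer groups of all its critical twists vanish, under mild hypotheses. The prime $p$ may be split, inert or ramified in the real quadratic field, and there is no restriction on the slope.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An Euler system gives a bound for a Selmer group only when one of its classes is known to be non-zero, and this can be harder to prove than the existence of the system. Lei, Loeffler and Zerbes \cite{LLZ} constructed an Euler system for the Asai representation of a Hilbert modular form over a real quadratic field, but their proof that it is non-trivial assumes a conjecture on injectivity of regulators. Grossi, Loeffler and Zerbes \cite{GLZ} have since proved non-triviality, and the resulting case of the Bloch--Kato conjecture, for non-parallel weights when $p$ is split and the form is ordinary at both primes above $p$. In this paper we remove the splitting and ordinarity assumptions.

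Let $F$ be a real quadratic field, with real embeddings $\theta_1,\theta_2$. Let $\cF$ be a Hilbert newform over $F$ without complex multiplication, of any level and character, and of weight $(k+2,k'+2)$ with $k>k'\ge0$ and $k=k'\bmod 2$. We write $\pi$ for the associated unitary automorphic representation. Let $p$ be any prime, fix an isomorphism $\overline{\QQ}_p\cong\CC$, and let $\fp\mid p$ be the prime of $F$ determined by $\theta_2$. Let $V=M_L(\cF)$ be the Asai representation as in \cite{LLZ}, with coefficients in a sufficiently large finite extension $L/\Qp$, and let $P_\ell(\cF,X)$ be its Euler factor at $\ell$. Our only local hypothesis is the following:
\begin{itemize}
\item[(Reg)] Either $\pi_\fp$ is a principal series representation induced from two distinct characters, or $p$ splits in $F$ and $\pi_\fp$ is not supercuspidal.
\end{itemize}
It holds whenever $\cF$ is ordinary at $\fp$, and for all $p$ outside a set of density zero.

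\begin{ltheorem}\label{thm:A}
Assume (Reg), and let $j$ be an integer with $\frac{k+k'}{2}<j\le k$. There exist a finite set of primes $S\ni p$, a Galois-stable lattice $T\subset V^*(-j)$, and classes $z_m\in H^1(\QQ(\mu_m),T)$ for square-free $m$ coprime to $S$, with the following properties.
\begin{enumerate}[(i)]
\item For primes $\ell\nmid m$ outside $S$ we have $\norm^{m\ell}_m(z_{m\ell})=P_\ell(\cF,\ell^{-1-j}\sigma_\ell^{-1})\,z_m$, where $\sigma_\ell$ is the arithmetic Frobenius.
\item The dual exponential $\exp^*(z_1)$ at $p$ is non-zero. In particular $z_1\ne0$.
\item For every $m$, $\exp^*(z_m)$ lies in $\QQ(\mu_m)\otimes_\QQ L\cdot\exp^*(z_1)$.
\end{enumerate}
\end{ltheorem}

The critical values of the Asai $L$-function are at $s=1+j$ for $k'<j\le k$. None of them is zero, so the Bloch--Kato conjecture \cite{BK} predicts that the corresponding Selmer groups vanish. To prove this we need the usual hypothesis of the Euler system method, in its characteristic zero form:
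\begin{itemize}
\item[(Im)] There is $\tau\in G_{\QQ(\mu_{p^\infty})}$ such that $V/(\tau-1)V$ is one-dimensional.
\end{itemize}
If $\cF$ has trivial character, this holds for every $p$ with $F\not\subset\QQ(\mu_{p^\infty})$; see Lemma \ref{lem:image}.

\begin{ltheorem}\label{thm:B}
Assume (Reg) and (Im). Then for every integer $j$ with $k'<j\le k$,
\[ \Hf(\QQ,V^*(-j))=0\qquad\text{and}\qquad \Hf(\QQ,V(1+j))=0. \]
\end{ltheorem}

In \cite{GLZ} this vanishing is proved when $p$ is odd and split, $\cF$ is unramified and ordinary at both primes above $p$, a big image condition holds, and $P_p(\cF,X)$ does not vanish at any power of $p$. We know of no earlier result of this kind at inert, ramified or non-ordinary primes. For Rankin--Selberg convolutions, non-ordinary primes were treated in \cite{LZ}.

The proof in \cite{GLZ} computes syntomic regulators for $j\le k'$, and reaches the critical range using a $p$-adic $L$-function over a Hida family. We instead compute the dual exponential directly (Theorem \ref{thm:ERL}). On modular curves, such computations go back to Kato \cite{Kato04} (see also \cite{BSV}) and can be made with $q$-expansions. Here the answer lies in coherent $H^1$ of a surface, and we use the geometric Sen theory of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. For $j>k'$ the Clebsch--Gordan map of \cite{LLZ} has to be replaced by a kernel with a pole. We show that the dual exponential is the residue at this pole, which is an Asai period integral.

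\begin{remark*}
One would like Theorem \ref{thm:B} with no condition at $p$, and we have not proved this. The missing cases are those where $\pi_\fp$ is supercuspidal, or where $p$ is not split and $\pi_\fp$ is special or induced from two equal characters. Hypothesis (Reg) is used only to obtain the classes of Proposition \ref{prop:lift}. We also prove nothing about parallel weights, about the individual classes with $j\le k'$, or about the Iwasawa main conjecture.
\end{remark*}

\section{Setup and notations}

Until \S\ref{sect:end} we fix $j$ with $\frac{k+k'}2<j\le k$, and put
\[ r=2j-k-k',\qquad W=V^*(-j). \]
Thus $r$ is even and $2\le r\le k-k'$.

\subsection{Groups and Shimura varieties}

As in \cite{LLZ}, let $G=\Res_{F/\QQ}\GL_2$, let $G^*$ be the subgroup of elements with determinant in $\mathbf{G}_m$, and let $\iota:H=\GL_2\hookrightarrow G^*$. We write $N\subset G^*$ for the group of matrices $n(x)=\stbt1x01$, and $K(p^n)$ for principal congruence subgroups, with $n\ge2$. The Shimura varieties of $G,G^*,H$, at sufficiently small levels, are $Y,Y^*,Y_H$. They are defined over $\QQ$, and a bar denotes base change to $\overline\QQ$.

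We normalise local systems so that the standard representation gives the relative $H^1$ of the universal abelian variety. So the Tate module is a space of row vectors, and $\det$ gives $\Qp(-1)$. On $Y$, a coefficient module is always twisted by the power of $\theta_2\circ\det$ which makes the centre act through the norm. On $Y^*$ this is a Tate twist, which we cancel. With these conventions $\varinjlim H^2_c(\overline Y,\Sym^k\otimes\Sym^{k'})$ contains $\pi_f\otimes V$ \cite[\S4.4]{LLZ}, where the action of $G^*(\Af)$ on $\pi_f$ is the unitary one times $|\det|^{-(k+k')/2}$.

Cohomology with Banach coefficients means continuous \'etale cohomology of a stable lattice $M^\circ$, with $p$ inverted. Over $\QQ$ we put $R\Gamma_c(Y,-)=R\Gamma(G_\QQ,R\Gamma_c(\overline Y,-))$.

Let $\Delta$ be the discriminant of $F$ and $\psi_\QQ$ the standard additive character. We use Whittaker models for $\psi(x)=\psi_\QQ(\operatorname{Tr}(x/\sqrt\Delta))$, which is everywhere unramified and trivial on the ad\`eles of $\QQ$. Choose $b_0\in\cO_F$ with $\operatorname{Tr}(b_0/\sqrt\Delta)=1$.

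\subsection{Coefficient modules}

Matrices act on functions of a row vector $\sx=(s',s)$ by right translation. Let $P_d$ be the space of homogeneous polynomials of degree $d$ over $L$. For $d\in\ZZ$, let $A_d(n)=s^dL\langle s'/p^ns\rangle$, a space of homogeneous analytic functions near $e_0=(0,1)$. Put
\[ Q(n)=A_{k'}(n)/P_{k'},\qquad \tA(n)=\big(A_{k'}(n)\oplus P_{k'}\cdot\log s\big)/P_{k'}. \]
These are Banach representations of $K(p^n)$, and there is an exact sequence $0\to Q(n)\to\tA(n)\to P_{k'}\to0$. When $n$ is omitted we mean the direct system, and cohomology means the direct limit over $n$, the level at $p$ being $K(p^n)$. In a tensor product $P_k\otimes M$, the group acts on $P_k$ (with variable $\sy$) through $\theta_1$, and on $M$ through $\theta_2$.

We need three equivariant differential operators. The first is
\[ \nabla=(\sw\cdot\partial_\sx)^{k'+1}:\ P_k\otimes\tA\longrightarrow\bN:=P_k\otimes P_{k'+1}\otimes A_{-1}, \]
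where $\sw$ is the variable of $P_{k'+1}$; no logarithm survives $k'+1$ differentiations. The second is Bol's operator $\Bol:A_d\to A_{-d-2}\otimes\det^{d+1}$ for $d\ge0$, defined by $(\sw\cdot\partial_\sx)^{d+1}f=\det(\sw,\sx)^{d+1}\Bol(f)$. It identifies the systems $Q$ and $A_{-k'-2}\otimes\det^{k'+1}$. The third, which is equivariant only for $H$, is
\[ \Omega:\bN\to A_{r-2}\otimes\det{}^{j-r+1},\qquad
\Omega(f)=\det(\partial_\sy,\partial_\sx)^{k-j}\det(\partial_\sy,\partial_\sw)^{k'+1}f\,\big|_{\sy=\sx}. \]

\begin{definition}
The \emph{critical Clebsch--Gordan map} is
\[ CG^{[j]}=\Bol\circ\,\Omega\circ\nabla:\ P_k\otimes\tA\to A_{-r}\otimes\det{}^j. \]
\end{definition}

\subsection{A vanishing lemma}

\begin{lemma}\label{lem:vanish}
Let $M$ be a Banach representation on which an open subgroup acts analytically through $\theta_2$, with the same Casimir eigenvalue as $P_{k'}$. For $i\le1$, the groups $H^i$ and $H^i_c$ of $\overline Y$ or $\overline Y{}^*$ with coefficients in $(P_k\otimes M)^\circ/p^e$ are killed by a power of $p$ independent of $e$.
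\end{lemma}

\begin{proof}
We may pass to finite covers, so consider a component whose fundamental group $\Gamma$ is a principal congruence subgroup of $\SL_2(\cO_F)$. By the congruence subgroup property \cite{Serre}, its profinite completion is its ad\`elic closure $K^p\times K_p$. The cohomology of $\Gamma$ in degrees $\le1$ is that of this completion, and $K^p$ has finite abelianisation. So for $H^i$ it is enough to bound the cohomology of $K_p$. For $H^i_c$ we must also bound $H^0$ of the closure $B\subset K_p$ of the stabiliser of each cusp.

By the open mapping theorem, it suffices to show that $P_k\otimes M$ has no continuous cohomology for $K_p$ or $B$. By Lazard's isomorphism \cite{Tamme} this can be checked on Lie algebras. For $K_p$ the Lie algebra over $L$ is $\mathfrak{sl}_2\times\mathfrak{sl}_2$, and the first Casimir element acts invertibly since $k>0$. For $B$ it is $\mathfrak n_1\oplus\mathfrak n_2\oplus L(h_1-h_2)$. On $\mathfrak n_1\oplus\mathfrak n_2$-cohomology, the Casimir elements give $(h_1-k)(h_1+k+2)=0$ and $(h_2-k')(h_2+k'+2)=0$. So $h_1-h_2$ is invertible, since $k\ne k'$.
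\end{proof}

\section{Eigenforms and overconvergent classes}

\subsection{Galois representations}

Let $\rho$ be the standard representation of $G_F$ attached to $\cF$, and $\rho^\sigma$ its conjugate. Then $V$ is a Tate twist of the tensor induction of $\rho$, with Hodge numbers $0,k'+1,k+1,k+k'+2$. We shall use that $\pi$ is tempered, and that $\rho$ matches $\pi$ under the local Langlands correspondence at all finite places, including those above $p$ \cite{Blasius, Skinner}.

\begin{lemma}\label{lem:image}\
\begin{enumerate}[(i)]
\item The image of $G_{F^{\mathrm{ab}}}$ under $\rho\times\rho^\sigma$ is Zariski dense in $\SL_2\times\SL_2$.
\item Let $\QQ(\varepsilon)$ be the field cut out by the restriction to $\QQ$ of the character of $\cF$. If $F\not\subset\QQ(\varepsilon)(\mu_{p^\infty})$, then (Im) holds.
\item The primes $p$ for which (Reg) can fail have density zero.
\end{enumerate}
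\end{lemma}

\begin{proof}
As $\cF$ is not CM, the Zariski closure of the image of $\rho$ contains $\SL_2$. The adjoints of $\rho$ and $\rho^\sigma$ have different Hodge numbers at $\theta_1$, so they are not isomorphic on any open subgroup. Goursat's lemma gives (i).

If $\tau\notin G_F$ and $\rho(\tau^2)$ has eigenvalues $a,b$, then $\tau$ has eigenvalues $a,b,\pm\sqrt{ab}$ on the tensor induction. By (i), we have $a\ne b$ on a Zariski dense open subset of the image of each coset $G_{F^{\mathrm{ab}}}\tau$. In (ii) we can choose a coset which fixes $\mu_{p^\infty}$ and on which $ab=1$; the eigenvalue $1$ is then simple whenever $a\neq b$. Finally, Chebotarev's theorem shows that the inert primes with equal Satake parameters have density zero, which gives (iii).
\end{proof}

\subsection{Refinements}

A \emph{refinement} is a character $\mu$ of $F_\fp^\times$ such that $\phi_\mu=\mu\cdot1_{\cO_\fp}$ lies in the Kirillov model of $\pi_\fp$. This vector is fixed by $K_\fp=\{\gamma=\stbt1*01\bmod\fp^n\}$ for large $n$. It is an eigenvector for the Hecke operators of the matrices $\stbt a001$ with $0\ne a\in\cO_\fp$. Let $U_\fp$ be the operator for a uniformiser $\varpi$, normalised by omitting the twist by $\theta_2\circ\det$. Let $\alpha$ be its eigenvalue; the \emph{slope} is the valuation of $\alpha$, where $\varpi$ has valuation $1$.

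For $\lambda\in\ZZ$, let $\cD_\lambda$ be the Banach dual of the space of functions of $\sz=(z_0,z_1)$ which are homogeneous of degree $\lambda$ and analytic for $|z_1/z_0|\le1$. A matrix $h$ acts by pushforward along $\sz\mapsto\sz\cdot\adj(\theta_2h)$. Integrating $\det(\sz,\sx)^{k'}$ gives a surjection $\cD_{k'}\to P_{k'}$, whose kernel we call $\cD^0$. At level $K(p^n)$ it factors through the map
\begin{equation}\label{eq:kernel}
\cD_{k'}\to\tA(n)\qquad\text{given by integrating}\quad\det(\sz,\sx)^{k'}\log\det(\sz,\sx).
\end{equation}
This is equivariant, because adding a constant to the logarithm only adds a polynomial in $\sx$.

We call $\mu$ \emph{critical} if the eigenvalues of $\phi_\mu$ at $\fp$, together with those of $\pi$ at almost all primes, occur in $H^*_c(\overline Y,P_k\otimes\cD^0)$ at some level.

\begin{proposition}
If (Reg) holds, there is a refinement which is not critical.
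\end{proposition}

\begin{proof}
Pushforward along $z\mapsto\varpi z-b$ has norm at most $|\varpi|^{k'+1}$ on $\cD^0$. So a refinement of slope $<k'+1$ is not critical (this is Stevens' control argument). If $p$ splits and $\pi_\fp$ is not supercuspidal, there is a refinement of slope $\le(k'+1)/2$. It remains to show that two distinct refinements cannot both be critical. We use the interpolation of crystalline periods, an idea due to Kisin \cite{Kisin}.

Suppose $\mu$ is critical. By Bol's operator, its eigensystem $x_0$ occurs in the finite slope cohomology of
\[ M_\lambda=P_k\otimes\cD_\lambda\otimes(\theta_2\circ\det)^{(k-\lambda)/2} \]
for $\lambda=\lambda_0=-k'-2$. As $\lambda$ varies in a small disc around $\lambda_0$, the part of $R\Gamma_c(\overline Y,M_\lambda)$ of bounded slope is a perfect complex compatible with base change \cite{Hansen}. Its fibre at $\lambda_0$ is concentrated in degree 2, by Lemma \ref{lem:vanish} and Poincar\'e duality. So it is a vector bundle near $\lambda_0$, and $x_0$ lies on a curve of eigensystems which is finite and surjective over a smaller disc. By the control argument, the points $x$ above large integers $\lambda=k\bmod2$ are classical. They are cuspidal since the weight is not parallel, and they accumulate at $x_0$.

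After passing to a finite cover of a neighbourhood of $x_0$, their Galois representations $\rho_x$ lie in a family specialising to $\rho$. Here we normalise the Hodge numbers of $\rho_x$ to be $\{0,k+1\}$ at $\theta_1$ and $\{\frac{k-\lambda}2,\frac{k+\lambda}2+1\}$ at $\theta_2$. Define a character $\delta_x$ of $F_\fp^\times$ by letting $\delta_x(a)$ be $\theta_2(a)^{(\lambda-k)/2}$ times the eigenvalue of $\stbt a001$ on the cohomology of $M_\lambda$. It varies analytically with $x$. At classical points, local-global compatibility gives a non-zero map of $(\varphi,\Gamma)$-modules
\[ \mathcal R(\delta_x)\to\mathbf D_{\mathrm{rig}}(\rho_x|_{G_{F_\fp}}). \]
The cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex in degrees $[0,2]$, compatible with base change \cite[\S4.4]{KPX}. By semicontinuity, there is such a map at $x_0$ too.

The character $\delta_{x_0}$ is de Rham. Its Hodge number at $\theta_2$ is $\frac{k+k'}2+1$, the larger of those of $\rho$. So the Hodge line of $\mathbf D_{\mathrm{pst}}(\rho|_{G_{F_\fp}})$ at $\theta_2$ is an eigenline for the Weil group, with character the smooth part of $\delta_{x_0}$. This character determines $\mu$.
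\end{proof}

\subsection{Lifting eigenclasses}

Fix a refinement $\mu$ which is not critical. By Lemma \ref{lem:vanish}, each $\phi\in\pi_f$ defines a class in $H^2_c(Y,V^*\otimes P_k\otimes P_{k'})$.

\begin{proposition}\label{prop:lift}
For $\phi\in\phi_\mu\otimes\pi_f^{\fp}$, the pullback of this class to $Y^*$ has a lift
\[ v_\phi\in H^2_c(Y^*,V^*\otimes P_k\otimes\tA) \]
such that $\phi\mapsto v_\phi$ is linear and $G^*(\Af^p)$-equivariant.
\end{proposition}

\begin{proof}
The complex $R\Gamma_c(\overline Y,P_k\otimes\cD^0)$ is represented by a finite complex of Banach spaces on which $U_\fp$ is compact. Choose $\mathsf T$ in the commutative Hecke algebra which kills $\phi$ and is invertible on the finite-dimensional generalised $\alpha$-eigenspace in cohomology. By Riesz theory, $u=U_\fp-\alpha+p^e\mathsf T$ is a quasi-isomorphism for large $e$. Its cone on a lattice has cohomology killed by a power of $p$. So $u$ is also bijective on $H^*_c(Y,V^*\otimes P_k\otimes\cD^0)$.

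Hence the class of $\phi$ has a unique lift to $H^2_c(Y,V^*\otimes P_k\otimes\cD_{k'})$ which is killed by $u$. This is the unique lift with the same Hecke eigenvalues as $\phi$, so it depends equivariantly on $\phi$. We pull it back to $Y^*$ and apply \eqref{eq:kernel}.
\end{proof}

\section{Asai--Flach classes in the critical range}

\subsection{Eisenstein classes}\label{sect:eis}

For a Schwartz function $\Phi'$ on $\Af^2$ vanishing at $0$, let $g_{\Phi'}\in\cO(Y_H)^\times\otimes\Qp$ be the corresponding combination of Siegel units \cite[\S1]{Kato04}. Thus the characteristic function of $(a,b)+\widehat\ZZ^2$ gives $g_{a,b}$, and $\Phi'\mapsto g_{\Phi'}$ is $H(\Af)$-equivariant.

From now on $\Phi$ denotes a $\Zp$-valued Schwartz function on $(\Af^p)^2$ with $\int\Phi=0$. Then the units $g_{\Phi\otimes\Phi_p}$, for $\Zp$-valued $\Phi_p$, have canonical lifts to $\cO(Y_H)^\times\otimes\Zp$, additive in $\Phi_p$. To see this, let $\cE$ be the curve isogenous to the universal one whose Tate module is a small lattice. Then $x\mapsto\Phi(-x)$ is a divisor of degree zero on $\cE$, supported on prime-to-$p$ torsion points. It is the divisor of an element of $\cO(\cE-\text{support})^\times\otimes\Zp$, unique up to constants. For suitable $e$ the norm $[p^e]_*$ fixes the divisor, and it acts on constants by $p^{2e}$. So exactly one such element is fixed by $[p^e]_*$. By uniqueness these elements are compatible with norms along isogenies, and with Kato's theta functions. Their values at $p$-power torsion points are the required lifts.

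Let $\Phi_n$ be the product of $\Phi$ and the characteristic function of $e_0+p^n\Zp^2$. The Kummer classes of the above units form a class with coefficients in the measures on $e_0+p^n\Zp^2$; it is a variant of the Eisenstein--Iwasawa class of \cite{Kings}. By integration it gives
\[ \Eis_{\Phi,n}\in H^1\big(Y_H(K),A_{-r}(n)^\vee(1)\big) \]
for any level $K$ which fixes $\Phi$ and is contained in $K(p^n)$ at $p$. This class is integral.

\subsection{Definition of the classes}

Let $v\in H^2_c(Y^*,V^*\otimes P_k\otimes\tA)$, of any level. The group $G^*(\Af^p)\times N(\Qp)$ acts on such classes, since $N$ fixes $e_0$.

\begin{definition}
For large $n$ and small $K$, we put
\[ z(v,\Phi)=p^{2n}\vol(K\cap\SL_2(\Af))\cdot\tr\big(\Eis_{\Phi,n}\cup\,CG^{[j]}\iota^*v\big)\in\varinjlim_M H^1(\QQ(\mu_M),W). \]
Here $\SL_2(\widehat\ZZ)$ has volume 1, and $\tr$ is the trace map from $H^3_c(Y_H(K),W(1))$ to $H^1$ of the field of constants of $Y_H(K)$.
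\end{definition}

The volume factor makes this independent of $K$. It is independent of $n$ as soon as $v$ is defined at level $K(p^n)$ with coefficients in $\tA(n)$. Indeed, $e_0+p^n\Zp^2$ is the disjoint union of $p^2$ translates of $e_0+p^{n+1}\Zp^2$ under $K(p^n)\cap\SL_2$, and these contribute equally.

Let $\ell\ne p$. An element $h\in H(\QQ_\ell)$ multiplies the canonical trivialisation of $\det\otimes\,\Qp(1)$ by $|\det h|^{-1}$, and acts on the roots of unity of order prime to $\ell$ by $\sigma_\ell^{\operatorname{ord}(\det h)}$. So after projecting to fields unramified at $\ell$ we have
\begin{equation}\label{eq:equiv}
z(hv,h\Phi)=|\det h|^{-j}\,\sigma_\ell^{\operatorname{ord}(\det h)}\,z(v,\Phi).
\end{equation}

\subsection{Norm relations}\label{sect:norm}

We follow the method of \cite{LSZ, Grossi}. Let $S$ be a finite set of primes containing those dividing $p\Delta$ and the level. Let $\phi$ be spherical outside $S$, and let $v$ be a linear combination of translates of $v_\phi$ at primes of $S$. Let $\Phi_S$ be a $\Zp$-valued Schwartz function at the primes of $S-\{p\}$, of integral zero.

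For $\ell\notin S$ let $\Phi_\ell$ be the characteristic function of $e_0+\ell^2\ZZ_\ell^2$, and $K_\ell$ its stabiliser in $H(\ZZ_\ell)$. Let $\Phi^{(m)}$ be $\Phi_S\otimes\bigotimes_{\ell\mid m}\Phi_\ell$, extended by the characteristic function of $\ZZ_\ell^2$ at the other primes. For a fixed, sufficiently divisible $M$ supported in $S$, put
\[ z_m=\prod_{\ell\mid m}\frac1{\ell\vol(K_\ell)}\cdot\norm^{mM}_m z\Big(\prod_{\ell\mid m}\big(1-n(b_0/\ell)_\ell\big)v,\ \Phi^{(m)}\Big). \]

\begin{proposition}\label{prop:norm}
After multiplication by a fixed power of $p$, the $z_m$ lie in the cohomology of a fixed lattice $T$, and satisfy Theorem \ref{thm:A}(i).
\end{proposition}

\begin{proof}
The group $\{h\in K_\ell:\det h=1\bmod\ell\}$ fixes $\Phi_\ell$ and lies in the conjugate of $G^*(\ZZ_\ell)$ by $n(b_0/\ell)$. We may use it as the level at $\ell$. The volumes then cancel, which proves integrality. As $H^0(\QQ^{\mathrm{ab}},W/T)$ is finite by Lemma \ref{lem:image}(i), it suffices to prove the relation rationally, on the eigenspace of each character $\chi$ of $\Gal(\QQ(\mu_m)/\QQ)$.

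Let $\chi_\ell$ be the unramified character with $\chi_\ell(\ell)=\chi(\sigma_\ell)^{-1}$, and let $s=r/2$. Vary only the data at $\ell$. By \eqref{eq:equiv}, any linear form on the $\chi$-eigenspace gives a functional on $\pi_\ell\otimes\mathcal S(\QQ_\ell^2)$ with the same $H(\QQ_\ell)$-equivariance as the zeta integral
\[ \cZ(\cW,\Phi')=\int_{(N\cap H)\backslash H}\cW(h)\,\Phi'(e_0h)\,\chi_\ell(\det h)\,|\det h|^s\,dh. \]
Such functionals form a space of dimension at most one. Indeed, none is supported at $0\in\QQ_\ell^2$, because the central character is unitary. So a functional is determined by a linear form on $\pi_\ell$ which is invariant under $N\cap H$ and transforms under $\stbt y001$ by $\chi_\ell(y)^{-1}|y|^{1-s}$. The compactly supported functions in the Kirillov model carry one such form. The quotient carries none, since the exponents of the Jacquet module have absolute value $|y|$.

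On the spherical data, $\cZ$ takes the value $P_\ell(\cF,\ell^{-1-j}\chi_\ell(\ell))^{-1}$ \cite{Flicker}. If $\cW^0$ is the normalised spherical vector, then
\[ \cZ\big((1-n(b_0/\ell))\cW^0,\Phi_\ell\big)=\vol(K_\ell)\int_{\ZZ_\ell^\times}\big(1-\psi_\QQ(y/\ell)\big)\,d^\times y=\vol(K_\ell)\frac{\ell}{\ell-1}. \]
The norm from $\QQ(\mu_{m\ell})$ acts on the $\chi$-eigenspace as $\ell-1$, and the relation follows.
\end{proof}

\section{The dual exponential}

\subsection{Period sheaves}

Fix a level away from $p$ and a smooth cone decomposition. Let $X_n$ be the toroidal compactification of $Y^*$ of level $K(p^n)$, as a log adic space over $L$ with boundary $\partial$. On its pro-Kummer \'etale site we have the sheaves $\hO$, $\BB^+_{\mathrm{dR}}$ and the logarithmic $\cO\BB^+_{\mathrm{dR}}$. A subscript $c$ denotes the kernel of restriction to the boundary. We use the following results of \cite{DLLZ, LanLZ}.
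\begin{itemize}
\item On a toric chart with coordinates $T_1,T_2$, the sheaf $\cO\BB^+_{\mathrm{dR}}$ is the ring of power series over $\BB^+_{\mathrm{dR}}$ in the $\log(T_a/[T_a^\flat])$.
\item The de Rham comparison for the universal abelian variety extends over the boundary.
\item For a finite local system $\mathbb L$, the group $H^*_c(\overline Y{}^*,\mathbb L)\otimes\cO_{\CC_p}$ is almost isomorphic to the geometric cohomology of $\mathbb L\otimes\hO{}^+_c$. The de Rham comparison for $H^*_c$ is induced by this and the Poincar\'e lemma, and it respects trace maps.
\end{itemize}
Our modules $M^\circ/p^e$ are unions of finite modules, so the almost isomorphism applies to them too.

Let $X=\varprojlim|X_n|$, a spectral space. An automorphic bundle on $X$ means the direct limit of the bundles on the $X_n$. Let $t$ be Fontaine's element, and $\BB=\BB^+_{\mathrm{dR}}/t^{j+1}$. For a coefficient system $M$ and a subquotient $\BB'$ of $\BB$, we define a complex on $X$ by
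\[ \cC(M,\BB')=\varinjlim_nR\nu_{n*}\big(M(n)\hot_L\BB'_c\big), \]
where $\nu_n$ is the projection to $|X_n|$. Its hypercohomology is the limit of the pro-Kummer \'etale cohomology groups of the $X_n$. We work over $L$, so cup product with $\lcyc\in H^1(L,\Qp)$ acts on it.

Write $\cV_1\oplus\cV_2$ for the Tate module tensored with $L$. Write $\cE_i$ for the corresponding summands of de Rham homology, and $\omega_i\subset\cE_i$ for their Hodge lines. We have Hodge--Tate maps $\HT_i:\cV_i\to\omega_i\otimes\hO$. Put
\[ Z=\{\HT_2(e_0)=0\}\subset X,\qquad \upsilon:U=X-Z\hookrightarrow X. \]
With $\omega^{a,b}=\omega_1^a\otimes\omega_2^b$, the two bundles which concern us are
\[ \omega'=\omega^{-k,k'+2}(-\partial)\quad\subset\quad\cN=\omega^{-k,1}\otimes\Sym^{k'+1}(\cE_2^\vee)(-\partial). \]
The inclusion is the last step of the Hodge filtration. Recall that $H^1(X,\omega')$ is the graded piece $\Gr^{k'+1}$ of the compactly supported de Rham $H^2$ with coefficients in $P_k\otimes P_{k'}$. We use the same notations, with a subscript $H$, for modular curves.

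\subsection{Expansions on the flag variety}\label{sect:exp}

The comparison isomorphism identifies $\cV_i\otimes\BB_{\mathrm{dR}}^+$ with the preimage of the Hodge line in the module of horizontal sections of $\cE_i\otimes\cO\BB^+_{\mathrm{dR}}$. Locally, choose a horizontal basis $e_i,e_i'$ such that $e_i,te_i'$ is a basis of $\cV_i\otimes\BB^+_{\mathrm{dR}}$. Then $\omega_i$ is spanned by $e_i+u_ie_i'$ with $u_i\in\Fil^1$. The Kodaira--Spencer isomorphism shows that $\cO\BB^+_{\mathrm{dR}}=\BB^+_{\mathrm{dR}}[[u_1,u_2]]$.

A section $f$ of $\omega^{-d_1,-d_2}$ is a function of bases of $\omega_1$ and $\omega_2$, homogeneous of degrees $d_1,d_2$. Write $f(e_1+u_1e_1',e_2+u_2e_2')=f^\sharp(u_1,u_2)$. A vector of $\cV_i\otimes\BB^+_{\mathrm{dR}}$ on which $\HT_i$ is invertible has the form $a_i(e_i+t\zeta_ie_i')$. We define a function of a pair of such vectors by
\[ \Psi(f)=a_1^{d_1}a_2^{d_2}\,f^\sharp(t\zeta_1,t\zeta_2). \]
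This does not depend on the bases. Indeed, there is a unique $\BB^+_{\mathrm{dR}}$-point of $\cO\BB^+_{\mathrm{dR}}$ at which the given vectors span the Hodge lines, and $\Psi(f)$ is the value of $f$ there. (Modulo $t$, this is the construction behind the Eichler--Shimura maps of \cite{AIS}.) We note four properties.
\begin{enumerate}[(a)]
\item Modulo $t^{j+1}$, $f^\sharp(t\zeta_1,t\zeta_2)$ is a polynomial in the $\zeta_i$ of degree $\le j\le k$. So if $d_1=k$, then $\Psi(f)$ lies in $P_k$ as a function of the first vector. If $f$ vanishes on $\partial$, the coefficients lie in $\BB_c$.
\item Expanding sections of $\cE_2^\vee$ in the dual basis, we obtain $\Psi_\cN:\cN\to\bN\hot\BB_c$ over $U$. For $f\in\omega'$ we have $\Psi_\cN(f)=\Psi(f)(\sy,\sx)\langle\sx,\sw\rangle^{k'+1}$. Here $\langle\ ,\ \rangle$ is the Weil pairing on $\cV_2$, with values in $L(1)\subset t\BB^+_{\mathrm{dR}}$.
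\item $\Psi$ commutes with restriction to modular curves. The operators $\Omega$ and $\Bol$ can equally be written in the coordinates $(a_i,a_iu_i)$. They then define algebraic differential operators $\RC:\iota^{-1}\cN\to\omega^{2-r}(-\partial)$ and $\Bol:\omega^{2-r}\to\omega^r$ on $X_H$. Since $u_i=t\zeta_i$, the map $\Psi$ intertwines the two versions, with one factor of $t$ for each factor of $\det$.
\item The operator $\Bol$ is $\pm(q\frac d{dq})^{r-1}$ on $q$-expansions. On $\omega'$, the operator $\RC$ is a Rankin--Cohen bracket $\iota^*\sum_ac_a\partial_{\tau_1}^a\partial_{\tau_2}^{k-j-a}$. We have $c_0\ne0$: up to a non-zero normalising constant, it is the factor obtained by differentiating $a_1^k$ a total of $k+k'+1-j\le k$ times.
\end{enumerate}

\subsection{The local cohomology}

The next computation is a case of geometric Sen theory \cite{Pan, RC}. We give the argument, because we need the boundary condition and the arithmetic Galois action.

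\begin{proposition}\label{prop:sen}\
\begin{enumerate}[(i)]
\item The cohomology sheaves of $\cC(P_k\otimes P_{k'},t^{k'+1}\BB)$ are $\omega'$ in degrees 1 and 2, and zero otherwise.
\item We have $\cC(P_k\otimes Q,t^{k'+1}\BB)\cong\upsilon_!\omega'\oplus\upsilon_!\omega'[-1]$.
\item On $Z$, the natural maps from $\cC(P_k\otimes\tA,t^{k'+1}\BB)$ to $\cC(P_k\otimes\tA,\BB)$ and to the complex in (i) are quasi-isomorphisms.
\item On $U$, the map $(\Psi_\cN,\ \lcyc\cup\Psi_\cN):\cN\oplus\cN[-1]\to\cC(\bN,\BB)$ is a quasi-isomorphism. Under (ii) and (iv), $\nabla$ induces the inclusion $\omega'\subset\cN$.
\end{enumerate}
\end{proposition}

\begin{proof}
We compute the stalks of $\cC(P_k\otimes M,\hO(m))$ for $m\le k$. Choose a toric chart $\operatorname{Spa}R$ at finite level. Adjoin the $p$-power roots of unity and of the coordinates, giving a tower $R_\nu$ with completion $R_\infty$ and group $\Gamma\subset\Zp(1)^2\rtimes\Zp^\times$. The cohomology is the $\Gamma$-cohomology of the sections over $R_\infty$. (The roots of order prime to $p$ needed at the boundary contribute no higher cohomology.) As the coefficients are $\QQ$-vector spaces, our assertions can be checked on stalks after passing to the finite covers $R_\nu$.

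Over $R_\infty$ we can choose the bases so that, modulo $t$, the $a_i$ are $\Gamma$-invariant and the $\zeta_i$ are $R$-linear combinations of the $t^{-1}\log(T_a/[T_a^\flat])$. Then $R\otimes\operatorname{Lie}\Gamma$ has a basis acting by
\[ \partial_{\zeta_1},\qquad\partial_{\zeta_2},\qquad\Theta=m-\zeta_1\partial_{\zeta_1}-\zeta_2\partial_{\zeta_2}. \]
Let $\zeta=\zeta_2$. For large $n$, the disc defining $A_d(n)$ has the form $|\zeta-\zeta(e_0)|\le|c|$ near a point of $U$, and $|\zeta^{-1}|\le|c|$ near a point of $Z$, with $c$ a unit of $\hO$. We may replace $\zeta(e_0)$ and $c$ by close approximations defined at finite level, and rename that level $R$. The sections over $R_\infty$ are then $M'\hot_RI_\infty$. Here $I_\infty$ is the ideal of the boundary, and $M'$ is a Banach $R$-module of series in $\zeta_1,\zeta_2$ on which an open subgroup of $\Gamma$ acts analytically. For $\tA$ near $Z$, we can use $\log\zeta$ in place of $\log s$, since they differ by an analytic function and a constant.

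Tate's normalised traces split $I_\infty$ as the sum of the boundary ideal of $R_\nu$ and three further pieces. On each of these pieces, some $\gamma^{p^\nu}-1$ has an inverse bounded independently of $\nu$, for $\gamma$ one of three fixed generators of $\Gamma$. Since $\gamma^{p^\nu}$ tends to $1$ on $M'$, these pieces contribute no cohomology for large $\nu$. By Lazard's isomorphism, the stalk is therefore Lie algebra cohomology.

The kernel and cokernel of $\partial_\zeta$ on germs have the following bases. In brackets we give the weight, where $\zeta$ and $d\zeta$ have weight 1.
\[
\begin{array}{l|ll}
M&\text{kernel}&\text{cokernel}\\\hline
P_d&1\ \ [0]&\zeta^d\,d\zeta\ \ [d+1]\\
A_d\text{ on }U&1\ \ [0]&0\\
Q\text{ on }U&\zeta^{k'+1}\ \ [k'+1]\quad&0\\
Q\text{ on }Z&0&\zeta^{-1}d\zeta\ \ [0]\\
\tA\text{ on }Z&0&\zeta^{k'}\log\zeta\,d\zeta\ \ [k'+1]
\end{array}
\]
For the last two rows, note that on $Z$ the module $Q$ consists of series in $\zeta^{-1}$ without constant term, and $\tA$ is obtained by adding the $\zeta^i\log\zeta$ for $0\le i\le k'$.

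Now $\Theta$ acts on a class of total weight $w$ by $m-w$. So only the classes of weight $m$ survive, and each occurs twice, the second time multiplied by $\lcyc$. As $m\le k$, the factor $P_k$ contributes only its kernel, which gives $\omega_1^{-k}$. Filtering $\BB$ by powers of $t$, we obtain (i)--(iii), the isomorphism in (ii) being $\pm\Bol^{-1}\circ\,t^{k'+1}\Psi$. For (iv), filter $P_{k'+1}\otimes\hO$ by line bundles. The piece of weight $m$ contributes only to $\hO(m)$, and $\Psi_\cN$ identifies its contribution with the $m$-th graded piece of $\cN$. All the pieces occur, since $k'+1\le j$. The last assertion follows from \S\ref{sect:exp}(b).
\end{proof}

\begin{corollary}\label{cor:vanish}
The groups $H^0(X,\omega')$, $H^1(X,\upsilon_!\omega')$ and $H^0(Z,\omega')$ are zero.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:vanish} and the almost isomorphism above, the complexes in (i) and (ii) have no hypercohomology in degree 1. This gives the first two statements, and the third follows from them.
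\end{proof}

\subsection{A residue computation}

Write $\cC=\cC(P_k\otimes\tA,\BB)$ and $\cC^+=\cC(P_k\otimes\tA,t^{k'+1}\BB)$. Proposition \ref{prop:sen} gives $\cH^2(\cC^+)\cong\omega'$, and an exact sequence
\begin{equation}\label{eq:H1}
0\to\upsilon_!\omega'\to\cH^1(\cC^+)\xrightarrow{\ \mathrm{hdg}\ }\omega'\to0,
\end{equation}
in which $\mathrm{hdg}$ is projection to $P_k\otimes P_{k'}$ followed by the Hodge--Tate comparison. On $U$ we also have a morphism
\[ \mathrm{res}:\cC|_U\xrightarrow{\ \nabla\ }\cN\oplus\cN[-1]\to\cN[-1], \]
which extracts the coefficient of $\lcyc$. The following relation between the two is the main step of the paper.

\begin{proposition}\label{prop:residue}
There is a constant $C_0=\pm k'!$ with the following property. Near any point of $X$, each section $f$ of $\omega'$ has a lift $\beta(f)\in\cH^1(\cC^+)$ under $\mathrm{hdg}$ such that $\mathrm{res}(\beta(f))=C_0f$ on $U$.
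\end{proposition}

\begin{proof}
Choose a vector in $\Qp^2$, not proportional to $e_0$, on which $\HT_2$ is non-zero at the given point. Let $\sz$ vary in a small disc around it in $\mathbf P^1$. Consider
\[ \Xi=\Psi(f)(\sy,\sz)\cdot\langle\sz,\sx\rangle^{k'}\log\det(\sz,\sx)\cdot\langle\sz,d\sz\rangle. \]
It is homogeneous of degree $0$ in $\sz$ and invariant under the level group. So it is a 1-form on the disc with coefficients in $P_k\otimes\tA\hot t^{k'+1}\BB_c$, defined over a neighbourhood at finite level. The de Rham complex of germs on the disc is a resolution of the constants. Let $\beta(f)$ be the image of $\Xi$ under the resulting connecting map.

Projection to $P_k\otimes P_{k'}$ removes the logarithm from $\Xi$. Now $\Gr^0\cO\BB_{\mathrm{dR}}=\hO[\zeta_1,\zeta_2]$ with $\zeta_i=u_i/t$, and the graded Poincar\'e lemma is the de Rham complex in these variables. Viewed in $\Gr^{k'+1}$ of the de Rham complex, $f$ is the 1-form $\Psi(f)(\sy,\sz)\langle\sz,\sx\rangle^{k'}\langle\sz,d\sz\rangle$, the last factor being the Kodaira--Spencer map. Hence $\mathrm{hdg}(\beta(f))=f$, up to a universal sign which we absorb in $\beta$.

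Now work near a point of $U$, where $\sx$ and $\sz$ both have finite coordinates $\zeta_\sx,\zeta_\sz$. We have
\[ \nabla\Xi=k'!\,\Psi(f)(\sy,\sz)\,\langle\sz,\sw\rangle^{k'+1}\frac{\det(\sz,d\sz)}{\det(\sz,\sx)}
=\frac{J(\zeta_\sz)\,d\zeta_\sz}{\zeta_\sx-\zeta_\sz}, \]
where $J$ is a polynomial in $\zeta_\sz$, and $J(\zeta_\sx)=k'!\,\Psi_\cN(f)$ by \S\ref{sect:exp}(b). For local generators $h,h'$ of $\omega_2^{-1}$, put
\[ w=\frac{\det(\sz,\sx)}{\Psi(h)(\sy,\sx)\,\Psi(h')(\sy,\sz)}. \]
Functions of finite level are dense in $\hO$. So after shrinking the discs and the neighbourhood, and raising the level, we can choose $h,h'$ such that $w$ is close to $1$ modulo $t$. Then $\log w$ converges.

The form $\nabla\Xi+J(\zeta_\sx)\,d_\sz\log w$ is invariant. It has no pole at $\zeta_\sz=\zeta_\sx$, so it is a polynomial form in $\zeta_\sz$. It therefore has a unique primitive vanishing at $\sz=\sx$, which is invariant by uniqueness. (All these expressions are $a_1^k$ times polynomials in $t\zeta_1$, so they lie in $P_k$.) Thus $\nabla\Xi$ has a primitive equal to $-J(\zeta_\sx)\log w$ plus an invariant term. The denominator of $w$ is invariant, while its numerator transforms by $\chi_{\mathrm{cyc}}^{\pm1}$. So the coboundary of this primitive is $\pm\lcyc\cup k'!\,\Psi_\cN(f)$.
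\end{proof}

\subsection{Coherent classes}\label{sect:coh}

By Proposition \ref{prop:sen}(iii), $\cC|_Z$ has cohomology $\omega'|_Z$ in degrees 1 and 2. Let $\cC'$ be the fibre of $\cC\to(\cH^2\cC)|_Z[-2]$. Then $\cC'|_U=\cC|_U$ and $\cC'|_Z=\omega'|_Z[-1]$. Moreover $H^2(X,\cC')=H^2(X,\cC)$, since $H^0(Z,\omega')=0$.

By adjunction, $\mathrm{res}$ gives a morphism $\cC'\to R\upsilon_*\cN[-1]$. Its restriction to $Z$ goes from a sheaf in degree 1 to a complex in degrees $\ge1$, so it is determined by its effect on $\cH^1$. By Proposition \ref{prop:residue}, it is $C_0$ times the natural map through $\cN|_Z[-1]$. Now $\cN$ is the homotopy fibre product of $R\upsilon_*\cN$ and $\cN|_Z$ over $(R\upsilon_*\cN)|_Z$. So we obtain a morphism
\[ \mathrm{res}:\cC'\to\cN[-1] \]
on all of $X$, whose restriction to $Z$ is $C_0$ times the inclusion.

Let $v\in H^2_c(Y^*,V^*\otimes P_k\otimes\tA)$. An element $\eta\in\DdR(V)$ is a $G_L$-equivariant $L$-linear map $V^*\to B^+_{\mathrm{dR}}$. It sends $v$ to a class $\xi_\eta\in H^2(X,\cC)$, and we put
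\[ f_\eta=\mathrm{res}(\xi_\eta)\in H^1(X,\cN). \]

\begin{lemma}\label{lem:hodge}
If $v=v_\phi$ and $\eta\in\Fil^{k'+1}$, then $f_\eta$ is $C_0$ times the image of the class of $\phi\otimes\eta$ in $H^1(X,\omega')$.
\end{lemma}

\begin{proof}
In this case $\xi_\eta$ comes from $H^2(X,\cC^+)$, and hence from $H^2(X,\tau_{\le1}\cC^+)$, as $H^0(X,\omega')=0$. Both classes are obtained from its image in $H^1(X,\cH^1(\cC^+))$, by applying $\mathrm{res}$ and $C_0\,\mathrm{hdg}$ respectively. The difference of these two maps of sheaves kills the sections $\beta(f)$ and preserves $\upsilon_!\omega'$. By \eqref{eq:H1} it factors through $\upsilon_!\omega'$, and $H^1(X,\upsilon_!\omega')=0$.
\end{proof}

\subsection{The Eisenstein series}

Let $E_{\Phi,n}$ be the Eisenstein series of weight $r$ given on the identity component by
\[ \sum_{(u,b)\in\QQ^2}\Phi_n(u,b)\,(u\tau+b)^{-r}, \]
and on the others by equivariance. For $r=2$ we use Hecke's summation; the result is holomorphic since $\int\Phi=0$.

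Let $U'\subset U_H$ be quasi-compact and open. For large $n$, the function $\HT(\sx)^{-r}$ is a section of $A_{-r}(n)\hot\hO\otimes\omega^{-r}$ over $U'$. Pairing it with $\Eis_{\Phi,n}$, and using $R^1\nu_*\hO(1)=\Omega^1(\partial)=\omega^2$, gives a section $F_{\Phi,n}$ of $\omega^{2-r}$ over $U'$.

\begin{lemma}\label{lem:eis}
For large $n$ we have $\Bol(F_{\Phi,n})=C_1E_{\Phi,n}$, where $C_1\ne0$ depends only on $r$.
\end{lemma}

\begin{proof}
We may enlarge $U'$ to an $H(\Qp)$-translate of a strict neighbourhood of the anticanonical locus \cite[\S3.3]{Scholze}. At finite level, each of its components is finite and flat over a component of a strict neighbourhood of the ordinary locus, so it contains a cusp. It is therefore enough to compare $q$-expansions at the cusps in $U'$.

On a small disc around such a cusp, choose coordinates so that $(u,b)$ corresponds to the point $q^ue^{2\pi ib}$ of the Tate curve. Then $\HT(u,b)$ is $u$ times the canonical differential, and $u\ne0$ on the support of $\Phi_n$ at $p$. Put $\widetilde\Phi(u,u')=\int_{\Af}\Phi_n(u,b)e^{2\pi ibu'}db$. The map to $\Omega^1(\partial)$ sends a Kummer class to its logarithmic derivative. So for a locally constant function $\varphi$ on $\Qp$, the product formula for Siegel units shows that the integral of $\varphi(u)$ against the Eisenstein measure is sent to
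\[ \Big(\text{constant}-\sum_{uu'>0}\varphi(u)\,|u|\,\widetilde\Phi(u,u')\,q^{uu'}\Big)\frac{dq}q. \]
Both sides are continuous in $\varphi$, so this holds for $\varphi(u)=u^{-r}$. Applying $(q\frac d{dq})^{r-1}$ gives $-\sum|u'|^{r-1}\widetilde\Phi(u,u')q^{uu'}$. By Lipschitz's formula this is $-(r-1)!\,(2\pi i)^{-r}E_{\Phi,n}$; the constant term of $E_{\Phi,n}$ is zero because $\Phi_n(0,b)=0$.
\end{proof}

\subsection{The reciprocity law}

\begin{theorem}\label{thm:ERL}
Let $v$ and $f_\eta$ be as in \S\ref{sect:coh}, and let $g\in G^*(\Af^p)\times N(\Qp)$. Let $Y_H^0$ be a component of $Y_H(K)_\CC$, and use the corresponding embedding of the field of constants in $\CC\cong\overline\QQ_p$. Then for large $n$ and small $K$,
\[ \big\langle\exp^*z(gv,\Phi),\eta\big\rangle=C\,p^{2n}\vol(K\cap\SL_2(\Af))\int_{Y_H^0}\RC(gf_\eta)\cdot E_{\Phi,n}, \]
where $C\ne0$ depends only on $F,k,k',j$.
\end{theorem}

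\begin{proof}
By Kato's formula \cite[Ch.~II, \S1]{Kato93}, the image of a local class $z$ in the cohomology of $W\otimes B^+_{\mathrm{dR}}$ is $\exp^*(z)\cup\lcyc$. Apply $\eta$ and reduce modulo $t^{j+1}$. Leaving aside the normalising factors, the left-hand side is then the coefficient of $t^j\lcyc$ in
\begin{equation}\label{eq:pair}
\tr\big(\Eis_{\Phi,n}\cup\,CG^{[j]}\iota_g^*\xi_\eta\big),
\end{equation}
where $\iota_g:X_H\to X$ is induced by $h\mapsto hg$. Since $g$ fixes $e_0$ at $p$, we have $\iota_g^{-1}(U)=U_H$.

The image of $Z_H$ lies in the locus $Z'\subset Z$ where $\HT_1(e_0)$ also vanishes. This locus has a basis of neighbourhoods which are preimages of affinoids in minimal compactifications \cite[Theorem 4.1.1]{Scholze}. The cuspidal sheaf $\omega'$ has no higher direct images to the minimal compactification \cite{LanStroh}. Hence $H^2(Z',\cC')=H^1(Z',\omega')=0$, and the pullback of $\xi_\eta$ lifts to $H^2(X_H,\upsilon_!\iota_g^{-1}\cC)$.

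Apply $\nabla$ to this lift and use Proposition \ref{prop:sen}(iv). The component in $H^2(X_H,\upsilon_!\iota_g^{-1}\cN)$ is zero, because $X_H$ is a spectral space of dimension 1. So we obtain $\lcyc\cup\Psi_\cN(f_!)$, where $f_!\in H^1(X_H,\upsilon_!\iota_g^{-1}\cN)$ lifts the pullback of $f_\eta$. By \S\ref{sect:exp}(c),
\[ CG^{[j]}\iota_g^*\xi_\eta=\pm\,t^j\lcyc\cup\Psi\big(\Bol\RC(f_!)\big). \]
The class $f_!$ is supported in some quasi-compact $U'\subset U_H$. On $U'$, cup product with $\Eis_{\Phi,n}$ induces multiplication by $F_{\Phi,n}$, as a map $\omega^r(-\partial)\to\Omega^1$. So by compatibility of traces, the coefficient in \eqref{eq:pair} is, up to sign, the Serre duality trace of $\Bol\RC(f_!)\cdot F_{\Phi,n}$. The operator $\Bol$ is self-adjoint up to sign. By Lemma \ref{lem:eis} we obtain the trace of $\pm C_1\RC(f_!)\cdot E_{\Phi,n}$. Since $E_{\Phi,n}$ extends over $X_H$, we can forget the supports, and the trace is a fixed multiple of the stated integral.
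\end{proof}

\section{The period integral}

\subsection{Unfolding}

Let $\phi$ be the product of $\phi_\mu$ and the new vectors at the other primes, and form the classes $f_\eta$ for $v_\phi$. They are defined at some finite level. Let $S$ contain the primes dividing this level and $p\Delta$. The Hecke algebra of $G^*$ outside $S$ acts on $v_\phi$ by the eigenvalues of $\pi$. As Theorem \ref{thm:ERL} holds for all $g$, we may therefore replace $f_\eta$ by its projection to the generalised eigenspace of $\pi$.

\begin{lemma}
This eigenspace of $H^1(X_n,\cN)$ is spanned by the images of classes in $H^1(X_n,\omega')$ of cuspidal eigenforms on $G^*$ which are anti-holomorphic of weight $k+2$ in $\tau_1$ and holomorphic of weight $k'+2$ in $\tau_2$.
\end{lemma}

\begin{proof}
The graded pieces of $\cN$ are bundles $\omega^{-k,d}(-\partial)$ with $d\le k'+2$. The cohomology of their Serre duals is the relative Lie algebra cohomology of automorphic forms \cite{Su}. The eigenvalues for $G^*$ determine almost all local components of the adjoint lift of $\pi$ to $\GL_3$, which is cuspidal since $\cF$ is not CM. By strong multiplicity one for $\GL_3$, an automorphic representation of $G^*$ with these eigenvalues is cuspidal, and any cuspidal representation of $G$ containing it has the same adjoint lift as $\pi$. So its archimedean components are discrete series of weights $k+2$ and $k'+2$. These contribute to $H^1$ of $\omega^{-k,d}$ only when $d=k'+2$, and then in the way described.
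\end{proof}

So $f_\eta$ is represented by $\operatorname{Im}(\tau_1)^k\cF_\eta\,d\bar\tau_1$ for such a cusp form $\cF_\eta$, which we choose linearly in $\eta$. Let $\cW_\eta$ be the finite part of its $\psi$-Whittaker function, the sign of $\sqrt\Delta$ being chosen to match the archimedean type. By uniqueness of spherical Whittaker functions, $\cW_\eta$ is the product of a function at $S$ and the normalised spherical functions of $\pi$ outside $S$. By Lemma \ref{lem:hodge}, if $\eta$ spans $\Gr^{k'+1}\DdR(V)$, we can take $\cW_\eta$ to be a non-zero multiple of the Whittaker function of $\phi$. Hence
\begin{equation}\label{eq:nonzero}
\text{the linear form }\eta\mapsto\cW_\eta(1)\text{ is not zero.}
\end{equation}

In a Rankin--Cohen bracket the derivatives may be replaced by Maass--Shimura operators $\delta_1,\delta_2$. The operator $\delta_1$ kills $\operatorname{Im}(\tau_1)^k\cF_\eta$. So $\RC(gf_\eta)=c_0\,\delta^{k-j}\iota^*(gf_\eta)$, where $\delta$ is the operator on the modular curve. We integrate by parts. The form $\delta^{k-j}E_{\Phi,n}$ is a non-zero multiple of the real-analytic Eisenstein series of weight $k-k'$ attached to $\Phi_n$, at $s=r/2$. We have arrived at Asai's integral \cite{Asai, Flicker}. Summing over components against a Dirichlet character $\chi$ and unfolding, we find that the corresponding component of $\langle\exp^*z(gv_\phi,\Phi),\eta\rangle$ is the value at $s=r/2$ of
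\begin{equation}\label{eq:unfold}
C'p^{2n}\int_{(N\cap H)(\Af)\backslash H(\Af)}(g\cW_\eta)(h)\,\Phi_n(e_0h)\,\chi(\det h)\,|\det h|^s\,dh.
\end{equation}
Here $C'\neq0$, as the archimedean integral is a non-zero multiple of $\Gamma(1+j)$. For $r=2$ the value is the limit as $s$ decreases to $1$.

\subsection{Proof of Theorem \ref{thm:A}}

We choose the data of \S\ref{sect:norm}. At each $q\in S$, we apply to $v_\phi$ the operator
\[ \sum_{b\in q^{-e}\ZZ/q^e\ZZ}\psi_{\QQ,q}(-b)\,n(bb_0)_q, \]
with $e$ large. Its effect on $\cW_\eta\stbt y001$, for $y\in\QQ_q^\times$, is to multiply it by $q^{2e}$ times the characteristic function of $1+q^e\ZZ_q$. For $q\ne p$, let $\Phi_q$ be the characteristic function of a very small ball around $e_0$, as it is at $p$. For $\chi$ unramified at $S$, the primes of $S$ then contribute to \eqref{eq:unfold} a non-zero multiple of $\cW_\eta(1)$, the multiple being independent of $\eta$ and $\chi$.

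To arrange that $\int\Phi=0$ we use one more prime. Since $k\ne k'$, the conjugate $\pi^\sigma$ is not isomorphic to $\pi^\vee$. So there is a split prime $q_0=\mathfrak q\bar{\mathfrak q}\notin S$ with $\pi_{\bar{\mathfrak q}}\not\cong\pi_{\mathfrak q}^\vee$. Suppose the zeta integral $\cZ$ at $q_0$, for trivial $\chi$, vanished for all $G^*(\QQ_{q_0})$-translates of $\cW^0$ and all functions of integral zero. It would then define a non-zero $H(\QQ_{q_0})$-map from the span of these translates, which is a direct summand of $\pi_{q_0}$, to $|\det|^{1-r/2}$. The central character excludes this if $r>2$, and the choice of $q_0$ excludes it if $r=2$. So we can choose a translate, and a $\ZZ$-valued $\Phi_{q_0}$ of integral zero, for which $\cZ\ne0$. We add $q_0$ to $S$.

Proposition \ref{prop:norm} now gives classes $z_m$ satisfying (i). By \eqref{eq:unfold}, for each character $\chi$ modulo $m$, the $\chi$-component of $\langle\exp^*z_m,\eta\rangle$ has the form $C(m,\chi)\,\cW_\eta(1)$ with $C(m,\chi)$ independent of $\eta$. Moreover $C(1,1)$ is a non-zero multiple of the partial Asai $L$-function of $\pi$ at $s=r/2$. This is non-zero, by the Euler product if $r>2$, and by Shahidi's theorem \cite{Shahidi} if $r=2$. Together with \eqref{eq:nonzero} this proves (ii) and (iii).\qed

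\section{Bounding Selmer groups}

Our classes do not come with a $\Zp$-extension, and we need to use the local condition in Theorem \ref{thm:A}(iii). We therefore give Kolyvagin's argument in full. The auxiliary prime $q$ below replaces the $\Zp$-extension, as in \cite[\S9.1]{Rubin}.

\subsection{A derivative class}

Let $W'=W^*(1)=V(1+j)$, with lattice $T'$ dual to $T$, and let $y\in\Hf(\QQ,W')$. Since $W'$ is pure of weight $-r<0$, we have $\Hf(\QQ_\ell,W')=0$ for $\ell\ne p$. For the same reason, the localisation of $y$ at $p$ is $\exp(\eta)$ for some $\eta$. Global reciprocity gives $\langle\exp^*z_1,\eta\rangle=0$. By Theorem \ref{thm:A}(iii),
\begin{equation}\label{eq:local}
\langle\exp^*z_m,\eta\rangle=0\quad\text{for all }m.
\end{equation}

For $a$ an integer in an unramified extension $E/\Qp$, the class $\exp(a\eta)\in H^1(E,W')$ has denominator bounded independently of $E$ and $a$. Indeed, for large $e$ the map $\exp$ is the connecting map for the surjection of Banach spaces
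\[ W'\otimes t^{-e}(B^+_{\mathrm{cris}})^{\varphi=p^e}\to W'\otimes t^{-e}B^+_{\mathrm{dR}}/B^+_{\mathrm{dR}}, \]
and the elements $a\eta$ form a bounded set. After scaling $y$, we may therefore assume that it lies in $H^1(\QQ,T')$, that it is trivial at $\infty$ and at the primes of $S-\{p\}$, and that for every $\ell\notin S$ its localisation at $p$ is the norm of an integral class $\tilde y$ lifting $\exp(-\zeta_\ell\eta)$. We use the letters $z$ and $y$ for cocycles representing $z_1$ and $y$.

\begin{proposition}\label{prop:koly}
If $\tau'\in G_{\QQ(\mu_{p^\infty})}$ and $\det(1-\tau'\mid W)=0$, then
$\langle\adj(1-\tau')\,z(\tau'),\,y(\tau')\rangle=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:image}(i), there is $\gamma\in G_{\QQ(\mu_{p^\infty})}$ with $\det(1-\gamma\mid W)\ne0$. Fix $e\ge1$ and put $R=\cO_L/p^e$. Choose a prime $\ell\notin S$ with a Frobenius element $\Fr$ which agrees with $\tau'$ on $T/p^e$, on $\mu_{p^e}$, and on the cocycles $z,y$ modulo $p^e$. Let $d$ be the order of $\Fr$ on $T/p^e$.

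Next choose $q\notin S\cup\{\ell\}$ whose Frobenius agrees with $\gamma$ on $T/p^e$, such that $q-1$ is divisible by a large power of $p$, and $\ell$ is not a $p$-th power modulo $q$. These conditions are compatible, because adjoining $\ell^{1/p}$ is ramified at $\ell$. Then $\sigma_\ell^d$ has order divisible by $p^e$ in $G_q=\Gal(\QQ(\mu_q)/\QQ)$.

Put $\mathbf T=T\otimes R[G_q]$, and choose a surjection $c:\Gal(\QQ(\mu_\ell)/\QQ)\to\ZZ/p^e$. By Shapiro's lemma, $z_{\ell q}$ gives a cocycle $z^0+\epsilon z^1$ with values in $\mathbf T[\epsilon]/\epsilon^2$, on which $g\in G_\QQ$ acts by $(1+c(g)\epsilon)g$. By the norm relation we may assume that
\[ z^0=\det\nolimits_{R[G_q]}(1-\Fr\mid\mathbf T)\cdot z_q. \]
Note that $z_m$ is unramified outside $S$ and $m$, because $W(-1)$ has non-zero weight.

Choose a generator $\gamma_\ell$ of tame inertia at $\ell$ with $c(\gamma_\ell)=1$. The relation $\Fr\gamma_\ell=\gamma_\ell^\ell\Fr$ gives $(\Fr-1)z^1(\gamma_\ell)=z^0(\Fr)$. So the element
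\[ z^1(\gamma_\ell)+\adj(1-\Fr)\,z_q(\Fr)\in\mathbf T \]
is fixed by $\Fr$. It is therefore fixed by $\sigma_\ell^d\in G_q$, and so its image under the augmentation $\mathbf T\to T/p^e$ is zero. The image of $z^0$ is also zero, since $\det(1-\tau')=0$. Hence the image $\kappa$ of $z^1$ is a cocycle with values in $T/p^e$. By the norm relation at $q$,
\[ \kappa(\gamma_\ell)=-\det(1-\gamma)\,\adj(1-\tau')\,z(\tau'). \]

We apply global reciprocity to $\kappa$ and $y$. The cocycle $\epsilon\kappa$ is a reduction of $\norm^{\ell q}_\ell(z_{\ell q})$, which is a group ring multiple of $z_\ell$. So $\kappa$ is unramified outside $S\cup\{\ell\}$, and only the places $\ell$ and $p$ can contribute. By \eqref{eq:local}, the local pairing of $z_\ell$ and $\tilde y$ at $p$, with values in $\cO_L[\Gal(\QQ(\mu_\ell)/\QQ)]$, is zero. Reducing to $R[\epsilon]/\epsilon^2$ gives $\epsilon\langle\kappa,y\rangle_p=0$. So the term at $\ell$ vanishes too, and it is a unit times $\langle\kappa(\gamma_\ell),y(\Fr)\rangle$. Thus
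\[ \det(1-\gamma)\,\langle\adj(1-\tau')z(\tau'),y(\tau')\rangle=0\bmod p^e \]
for every $e$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}\label{sect:end}

Suppose first that $j>\frac{k+k'}2$, and that $y\ne0$ in $\Hf(\QQ,W')$. Let $G_0\subset G_\QQ$ be the kernel of the action on $W$ and $\mu_{p^\infty}$. By Lemma \ref{lem:image}(i), the Lie algebra of $G_\QQ/G_0$ is reductive and acts irreducibly on $W$ and $W'$. So $H^1$ of $G_\QQ/G_0$ vanishes for both. Since $z_1$ and $y$ are non-zero, it follows that $z(G_0)$ spans $W$ and $y(G_0)$ spans $W'$.

Let $\tau$ be as in (Im). The pairing $\langle\adj(1-\tau)\,\cdot\,,\cdot\,\rangle$ is a perfect duality between the lines $W/(\tau-1)W$ and $W'/(\tau-1)W'$. Apply Proposition \ref{prop:koly} to $\tau'=h\tau$ for $h\in G_0$. It shows that the images of $z(h)+z(\tau)$ and $y(h)+y(\tau)$ in these lines have product zero. Choose $h_1,h_2\in G_0$ such that $z(h_1)$ and $y(h_2)$ have non-zero images, and take $h=h_1^ah_2^b$. We obtain two non-zero polynomials in $a,b$ whose product vanishes on $\ZZ^2$, which is impossible. Hence $\Hf(\QQ,W')=0$.

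For any critical $j$, the Poitou--Tate formula \cite[\S II.2.2]{FPR} gives
\[ \dim\Hf(\QQ,W)-\dim\Hf(\QQ,W')=\dim\DdR(W)/\Fil^0-\dim H^0(\RR,W)=2-2=0. \]
This proves the theorem for $j>\frac{k+k'}2$.

Finally, let $k'<j\le\frac{k+k'}2$, and let $\overline\cF$ be the newform attached to $\pi^\vee$. It also satisfies (Reg) and (Im). We have $V^*(-j)=M_L(\overline\cF)(1+j')$ with $j'=k+k'+1-j$, and $\frac{k+k'}2<j'\le k$. So the case already proved applies.\qed

\begin{thebibliography}{DLLZ23}

\bibitem[AIS15]{AIS} F.~Andreatta, A.~Iovita, and G.~Stevens, \emph{Overconvergent Eichler--Shimura isomorphisms}, J. Inst. Math. Jussieu \textbf{14} (2015).

\bibitem[Asa77]{Asai} T.~Asai, \emph{On certain Dirichlet series associated with Hilbert modular forms and Rankin's method}, Math. Ann. \textbf{226} (1977).

\bibitem[Bla06]{Blasius} D.~Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, Noncommutative geometry and number theory, Vieweg, 2006.

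\bibitem[BK90]{BK} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[BSV26]{BSV} A.~Burungale and M.~Sangiovanni Vincentelli, \emph{Theta classes on modular curves and Euler systems II}, arXiv:2612.04472.

\bibitem[DLLZ23]{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu, and X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[Fli88]{Flicker} Y.~Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France \textbf{116} (1988).

\bibitem[FPR94]{FPR} J.-M.~Fontaine and B.~Perrin-Riou, \emph{Autour des conjectures de Bloch et Kato}, Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1, 1994.

\bibitem[Gro20]{Grossi} G.~Grossi, \emph{On norm relations for Asai--Flach classes}, Int. J. Number Theory \textbf{16} (2020).

\bibitem[GLZ24]{GLZ} G.~Grossi, D.~Loeffler, and S.L.~Zerbes, \emph{Asai--Flach classes, $p$-adic $L$-functions and the Bloch--Kato conjecture for $\mathrm{GO}(4)$}, arXiv:2407.17055.

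\bibitem[Han17]{Hansen} D.~Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, J. reine angew. Math. \textbf{730} (2017).

\bibitem[Kat93]{Kato93} K.~Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\mathrm{dR}}$}, Lecture Notes in Math. \textbf{1553}, 1993.

\bibitem[Kat04]{Kato04} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[KPX14]{KPX} K.~Kedlaya, J.~Pottharst, and L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[Kin15]{Kings} G.~Kings, \emph{Eisenstein classes, elliptic Soul\'e elements and the $\ell$-adic elliptic polylogarithm}, London Math. Soc. Lecture Note Ser. \textbf{418}, 2015.

\bibitem[Kis03]{Kisin} M.~Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. \textbf{153} (2003).

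\bibitem[LaLZ23]{LanLZ} K.-W.~Lan, R.~Liu, and X.~Zhu, \emph{De Rham comparison and Poincar\'e duality for rigid varieties}, Peking Math. J. \textbf{6} (2023).

\bibitem[LS14]{LanStroh} K.-W.~Lan and B.~Stroh, \emph{Relative cohomology of cuspidal forms on PEL-type Shimura varieties}, Algebra \& Number Theory \textbf{8} (2014).

\bibitem[LLZ18]{LLZ} A.~Lei, D.~Loeffler, and S.L.~Zerbes, \emph{Euler systems for Hilbert modular surfaces}, Forum Math. Sigma \textbf{6} (2018).

\bibitem[LSZ22]{LSZ} D.~Loeffler, C.~Skinner, and S.L.~Zerbes, \emph{Euler systems for $\mathrm{GSp}(4)$}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[LZ16]{LZ} D.~Loeffler and S.L.~Zerbes, \emph{Rankin--Eisenstein classes in Coleman families}, Res. Math. Sci. \textbf{3} (2016).

\bibitem[Pan22]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

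\bibitem[RC22]{RC} J.E.~Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid spaces}, arXiv:2205.02016.

\bibitem[Rub00]{Rubin} K.~Rubin, \emph{Euler systems}, Annals of Mathematics Studies \textbf{147}, 2000.

\bibitem[Sch15]{Scholze} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015).

\bibitem[Ser70]{Serre} J.-P.~Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. \textbf{92} (1970).

\bibitem[Sha81]{Shahidi} F.~Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. \textbf{103} (1981).

\bibitem[Ski09]{Skinner} C.~Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. \textbf{14} (2009).

\bibitem[Su18]{Su} J.~Su, \emph{Coherent cohomology of Shimura varieties and automorphic forms}, arXiv:1810.12056.

\bibitem[Tam15]{Tamme} G.~Tamme, \emph{On an analytic version of Lazard's isomorphism}, Algebra \& Number Theory \textbf{9} (2015).

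\end{thebibliography}
\end{document}
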